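\documentclass[10pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Krel}{\mathrm{K}_{\mathrm{rel}}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\can}{\mathrm{can}}
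\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}

\title{On the even algebraic K-groups of Morava K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all even integral algebraic K-groups of connective Morava K-theory $k(n)$, at every prime and every height $n\geq 1$. In positive degrees they are $\Z/p$ when the degree is divisible by $2p^{n+1}-2$, and zero otherwise. This gives the order of every K-group of $k(n)$ and of $K(n)$, including the degrees congruent to $0$ or $1$ modulo $2p-2$ that were left open by Angelini-Knoll and Bay{\i}nd{\i}r. The even computation holds over any perfect coefficient field. It rests on a family of hidden products in syntomic cohomology, which we derive from the Frobenius of $\MU$. We also identify the isomorphism type of the odd groups below degree $2p^{n+1}-2p$.
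\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Morava K-theories $K(n)$ play the role of prime fields in stable homotopy theory. It is therefore natural to ask for an analogue, for $K(n)$ and its connective cover $k(n)$, of Quillen's computation of the K-groups of finite fields \cite{Qui72}.

The first answers had finite coefficients. Ausoni and Rognes \cite{AR12} treated height one modulo $(p,v_1)$ for $p\geq5$. Angelini-Knoll, Hahn and Wilson \cite{AKHW} then used the motivic filtration of \cite{BMS19,HRW} to compute the syntomic cohomology of $k(n)$ modulo $(p,v_1,\dots,v_{n+1})$ for all $p$ and $n$.

Integral results were obtained recently by Angelini-Knoll and Bay{\i}nd{\i}r \cite{AKB}. They computed the ratio $|\K_{2r+1}(k(n))|/|\K_{2r}(k(n))|$, which reduces the problem of finding the orders of the K-groups to the even degrees. For $0<r\leq 2p^{n+1}-2$ they showed that $\K_{2r}(k(n))$ vanishes, apart from two cyclic groups $\Z/p^{m(r)}$ of undetermined order. For larger $r$ they showed that it vanishes if $p-1\nmid r$, and they left it as an undetermined finite $p$-group $A_r$ if $p-1\mid r$. At $p=2$ this leaves all but finitely many degrees open.

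In this work we determine all of the remaining even groups.

\subsection{Results and methods}
Let $\F$ be a perfect field of characteristic $p$, and put $\F_{\Frob}=\F/\{a^p-a: a\in\F\}$. As in \cite{AKB}, we let $k(n)$ be any $\bE_1$-ring form of connective Morava K-theory and set
\[
k(n)_\F=\bS_{W(\F)}\otimes k(n),\qquad \Krel(k(n)_\F)=\fib\big(\K(k(n)_\F)\to\K(\F)\big).
\]

\begin{thmx}[The even K-groups]\label{thmA}
Let $p$ be any prime, let $n\geq1$ and let $\F$ be a perfect field of characteristic $p$. Then
\[
\pi_{2r}\Krel(k(n)_\F)\cong
\begin{cases}
\F_{\Frob} & \text{if $r>0$ and $p^{n+1}-1\mid r$,}\\
0&\text{otherwise.}
\end{cases}
\]
Every element of even degree is a multiple of $\alpha_1\in\pi_{2p-3}\bS$, where $\alpha_1=\eta$ if $p=2$.
\end{thmx}

In the notation of \cite{AKB}, this says that $m(r)=1$, and that $A_r$ is $\Z/p$ or $0$ according as $p^{n+1}-1$ does or does not divide $r$. It also sharpens the even vanishing proved there for algebraically closed $\F$: the even relative groups all vanish if and only if $\F$ has no cyclic extension of degree $p$.

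For the following, let $\epsilon(r)=1$ if $r$ is a positive multiple of $p^{n+1}-1$, and let $\epsilon(r)=0$ otherwise.

\begin{thmx}[Cardinalities in all degrees]\label{thmB}
Let $\F_q$ be a finite field of characteristic $p$ and let $n\geq 1$. Then $\K_0(k(n)_{\F_q})=\Z$, and
\begin{align*}
\K_{2r}(k(n)_{\F_q})&\cong\Z/p^{\epsilon(r)} && (r\geq1),\\
|\K_{2r+1}(k(n)_{\F_q})|&=p^{\epsilon(r)}\,q^{\lfloor r/(p^n-1)\rfloor}\,(q^{r+1}-1) &&(r\geq0).
\end{align*}
\end{thmx}

\begin{corx}[Periodic Morava K-theory]\label{corC}
For $r\geq1$, the group $\K_{2r}(K(n)_{\F_q})$ is cyclic of order $p^{\epsilon(r)}(q^r-1)$, and $\K_{2r+1}(K(n)_{\F_q})$ has order $p^{\epsilon(r)}q^{\lfloor r/(p^n-1)\rfloor}(q^{r+1}-1)$.
\end{corx}

We do not determine the isomorphism type of the odd groups in general. The formula for their order might suggest that they agree, when $\epsilon(r)=0$, with the big Witt vectors that appear for the formal DGA $\F[v_n]$ in \cite[\S2]{AKB}. Our last result computes the odd groups in an initial range and shows that this is false at every odd prime.

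\begin{thmx}[The odd K-groups in low degrees]\label{thmD}
For $0\leq r<p^{n+1}-p$ there is an isomorphism
\[
\pi_{2r+1}\Krel(k(n)_\F)\cong W(\F)/p^{\lfloor r/(p^n-1)\rfloor}.
\]
\end{thmx}

For $\F[v_n]$ the corresponding groups are $\F^{\oplus\lfloor r/(p^n-1)\rfloor}$.

We now outline the proof of Theorem~\ref{thmA}. Our starting point is that of \cite[\S8]{AKB}. The even K-groups form the top line of integral syntomic cohomology, and modulo $(p,\dots,v_n)$ this line is $\F_{\Frob}[v_{n+1}]\{\partial\lambda_{n+1}\}$. We must show that it does not grow in any of the Bockstein spectral sequences for $v_n,\dots,v_1,p$. The obstacle met in \cite{AKB} is that their differentials need not be $v_{n+1}$-linear.

To get around this, we regard the top line as a right exact functor of a coefficient comodule. The Frobenius of $\MU$ supplies a cochain that has leading term $t^{1-p}$ and whose coboundary is $t_1$ modulo $[p](t)$ (Proposition~\ref{prop:c}). We use this cochain twice. First, it shows that the error term in the Leibniz rule for the $v_n$-Bockstein vanishes on the relevant classes (Proposition~\ref{prop:vn}). Second, it shows that $\partial\lambda_{n+1}$ is divisible by each of the classes $h_i=[t_1^{p^i}]$ for $i\leq n$ (Proposition~\ref{prop:hidden}). Since $v_ih_i$ is, to first order, the coboundary of $v_{i+1}$, this divisibility forces $v_i$ to act trivially for $i<n$.

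Products of this kind are suggested by the arithmetic duality proposed by Rognes \cite{Rog14}; see also \cite[\S1.2]{AKHW}. We do not assume any duality.

\subsection{Notation and conventions}
\begin{enumerate}
\item We fix $p$, $n\geq1$ and $\F$, and write $A=k(n)_\F$, $m=p^n-1$ and $\nu=p^{n+1}-1$. We choose an $\bE_1$-$\MU$-algebra structure on $k(n)$, which exists by \cite[Appendix~A]{AKHW}.
\item The spectrum $\MU$ is $p$-localized, and $\THH$, $\TC^-$, $\TP$ and $\TC$ are $p$-completed. We write $\TC^+=\THH_{hS^1}$. An element of $\pi_{2w}$ has \emph{weight} $w$.
\item We let $v_0=p,v_1,v_2,\ldots\in\MU_*$ be the Hazewinkel generators, so that $v_j$ has weight $p^j-1$. We put $I_j=(v_0,\dots,v_{j-1})$ and $Q_j=\MU_*/I_j$. Thus $Q_0=\MU_*$, and $v_j$ is an injective comodule endomorphism of $Q_j$ with cokernel $Q_{j+1}$.
\item For a complex of graded groups, $H^{s,w}$ is the weight $w$ part of $H^s$. For the complexes below, $s$ is the Adams weight of \cite{AKB,AKHW} and $2w-s$ is the degree.
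\end{enumerate}

\section{Syntomic cohomology with coefficients}

In this section we set up the complexes that we work with and state the results that we import.

\subsection{Background}\label{sec:background}
We use the $\MU$-based motivic filtration of \cite[Appendix~A]{HRW}, following \cite[\S8.1]{AKB}. Let $R\in\{\MU,A,\F\}$. The spectra $\THH(R/\MU^{\otimes\bullet+1})$ are connective and even, and for $R=\MU$ their homotopy groups are flat over $\MU_*$; see \cite[Example~4.2.3]{HRW} and \cite[\S8.1]{AKB}. Put
\[
L^\bullet=\pi_*\MU^{\otimes\bullet+1},\qquad \Lambda^\bullet=\pi_*(\MU^{\otimes\bullet+1})^{hS^1}=L^\bullet[[t]],\qquad P^\bullet(R)=\pi_*\TP(R/\MU^{\otimes\bullet+1}).
\]
Here $t$ is a complex orientation, of weight $-1$. The ideals $(t)$ and $J=([p](t)/t)$ of $\Lambda^\bullet$ are invertible. They do not depend on the orientation, so they are cosimplicial. The Nygaard filtration of the $\Lambda^\bullet$-module $P^\bullet(R)$ is given by
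\[
N^jP^\bullet(R)=t^j\,\pi_*\TC^-(R/\MU^{\otimes\bullet+1}),\qquad j\in\Z.
\]

\begin{defn}
A \emph{coefficient comodule} is an $\MU_*\MU$-comodule $M$ that is a finite iterated extension of comodules $Q_j$, each shifted up by a nonnegative weight. Let $M^\bullet$ be its cobar construction, a cosimplicial $L^\bullet$-module. We set
\[
P(R;M)=\Tot\big(P^\bullet(R)\otimes^{\mathbb L}_{L^\bullet}M^\bullet\big),\qquad
N^j(R;M)=\Tot\big(N^jP^\bullet(R)\otimes^{\mathbb L}_{L^\bullet}M^\bullet\big),
\]
and $\gr^j=N^j/N^{j+1}$. We omit $R$ from the notation when $R=A$.
\end{defn}

A coefficient comodule defines a finite module over $\gr^*_{\mathrm{ev}}\bS_{(p)}$. The complexes $\gr^0$, $N^0$ and $P$ are the tensor products of this module with $\gr^*_{\mathrm{mot}}$ of $\THH(R)$, $\TC^-(R)$ and $\TP(R)$. Short exact sequences of coefficient comodules give long exact sequences in cohomology. We will use the following consequences of the definition.
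\begin{itemize}
\item[(N1)] The filtration $N^*(R;M)$ is complete. Multiplication by $t^j$ identifies $H^{s,w+j}\gr^0$ with $H^{s,w}\gr^j$, and $\gr^0$ vanishes in negative weights. In weight $w$, the map $N^{-w}\to P$ is an equivalence.
\item[(N2)] If $I_hM=0$, there is a filtered pairing $N^i(A;Q_h)\otimes N^j(\MU;M)\to N^{i+j}(A;M)$. The complexes for $A$ and these pairings are $W(\F)$-linear.
\item[(N3)] For $R=\MU$ the tensor products need not be derived, and $N^j(\MU;M)$ is a subcomplex of the ordinary cochain complex $P(\MU;M)$.
\end{itemize}

The syntomic complex of $A$ is
\[
\Syn(M)=\fib\big(\varphi-\can\colon N^0(M)\to P(M)\big).
\]
We write $\partial\colon H^{s,w}P(M)\to H^{s+1,w}\Syn(M)$ for the boundary map. We also apply $\partial$ to classes in $H^*N^j(M)$, through the canonical map to $H^*P(M)$.

Finally, we recall how $\varphi$ interacts with the Nygaard filtration. Let $\xi$ be the standard character of $S^1$. Since $C_p$ acts trivially on $\xi^p$, the cyclotomic structure map induces compatible maps
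\[
\THH(A)\otimes S^{-j\xi}\longrightarrow\big(\THH(A)\otimes S^{-j\xi^p}\big)^{tC_p},\qquad j\geq0.
\]
The Euler classes of $\xi$ and $\xi^p$ are $t$ and $[p](t)$. The motivic Frobenius is constructed in \cite{HRW} by base change to an even cyclotomic cover of $\THH(\MU)$, and the even filtration of an equivariant $\THH(\MU)$-module does not depend on the cover. Applying this construction to the maps above extends $\varphi$ to a map of towers
\begin{equation}\label{eq:tower}
\varphi\colon N^j(M)\longrightarrow \Tot\big(J^j\otimes_{\Lambda^\bullet}P^\bullet(A)\otimes^{\mathbb L}_{L^\bullet}M^\bullet\big),\qquad j\geq0.
\end{equation}

\subsection{Recollections on Morava K-theory}
We abbreviate the class $\lambda_{n+1}$ of \cite{AKHW} to $\lambda$. Note that $\gr^0(Q_0)$ is a complex of $\MU_*$-modules, because $\THH(A)$ is an $\MU$-module.

\begin{thm}[Angelini-Knoll--Hahn--Wilson]\label{thm:AKHW}\leavevmode
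\begin{enumerate}
\item The cohomology of $\gr^0(Q_0)/v_n$ is $\F[\mu]/(\mu^{p^n})\otimes\F[\mu^{p^{n+1}}]\otimes\F\{1,\lambda\}$. Here $\lambda\in H^{1,p^{n+1}}$, and $\mu^j\in H^{0,j}$ maps to $\mu^j\in\THH_*(\F)=\F[\mu]$. Modulo $p$, the class $\lambda$ is the image of a class $\lambda\in H^{1,p^{n+1}}N^0(\MU;Q_1)$.
\item The group $H^2\Syn(Q_{n+2})$ is $\F_{\Frob}$, concentrated in weight $p^{n+1}$. The group $H^1\Syn(Q_{n+2})$ is concentrated in weights less than $p^{n+1}+p^n$.
\item For $0<d\leq p^{n+1}-p^n$ there is a class in $H^{1,p^{n+1}-d}\Syn(Q_{n+2})$ that is detected by $t^d\lambda$. That is, its image in $H^1N^0(Q_{n+2})$ lifts to a class in $H^1N^d(Q_{n+2})$ that maps to $t^d\lambda\in H^1\gr^d(Q_{n+2})$.
\end{enumerate}
\end{thm}

Part (1) is \cite[Proposition~2.2.10, Lemma~3.2.5, Theorem~4.5.2]{AKHW}. Parts (2) and (3) are the Adams weight $1$ and $2$ parts of \cite[Theorems~3.5.7 and~4.5.3]{AKHW}, which are restated in \cite[\S8.2]{AKB}. In the notation used there, $H^2$ is spanned by $\partial\lambda$, and $H^1$ is spanned by $\partial$, $\lambda$, the classes $t^d\lambda$, and the classes $\partial\bar\varepsilon_i\lambda$ of weight $p^{n+1}+p^i-1$ for $1\leq i\leq n$.

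For $j\geq 1$, we also write $\lambda\in H^1N^0(Q_j)$ for the image of the class in (1). By (1) and the $v_n$-Bockstein spectral sequence, $H^s\gr^0(M)=0$ for all $s\geq2$ and all $M$. So $H^1\gr^0$ is right exact, and
\begin{equation}\label{eq:H1THH}
H^{1,w}\gr^0(Q_j)=0\quad(w<p^{n+1}),\qquad H^{1,p^{n+1}}\gr^0(Q_j)=\F\{\lambda\}.
\end{equation}
By (N1), the complexes $N^j(M)$ and $P(M)$ also have no cohomology in degrees $s\geq 2$.

\begin{thm}[Angelini-Knoll--Bay{\i}nd{\i}r]\label{thm:AKB}\leavevmode
\begin{enumerate}
\item For $w\neq0$, the group $H^{s,w}\Syn(Q_0)$ vanishes unless $s\in\{1,2\}$. For these $s$, the motivic spectral sequence identifies it with $\pi_{2w-s}\Krel(A)$. Moreover, $H^{2,0}\Syn(Q_0)=0$.
\item If $\F=\F_q$, the groups $\pi_*\Krel(A)$ are finite $p$-groups, and for $r\geq0$
\[
|\pi_{2r+1}\Krel(A)|=q^{\lfloor r/m\rfloor}\,|\pi_{2r}\Krel(A)|.
\]
\end{enumerate}
\end{thm}

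These statements are proved for relative $\TC$ in \cite[\S8.2]{AKB} and \cite[\S4.4]{AKB}, respectively; for (1), note that the syntomic cohomology of $\F$ is concentrated in weight $0$. They pass to $\Krel$ by \cite{DGM13}. We also recall that $\Krel(A)$ is $(2m+1)$-connective, since the fiber of $A\to\F$ is $2m$-connective.

\subsection{The top line}
Our main object of study is the functor
\[
T(M)=H^2\Syn(M),\qquad T^w(M)=H^{2,w}\Syn(M).
\]
It is right exact, since $H^3\Syn=0$. By Theorem~\ref{thm:AKB} we have $T^{r+1}(Q_0)\cong\pi_{2r}\Krel(A)$. In particular, $T^w(M)=0$ for all $M$ and all $w\leq0$.

\begin{lem}\label{lem:nak}
If $v_jT(Q_j)=v_j^2T(Q_j)$, then $v_jT(Q_j)=0$ and $T(Q_j)\to T(Q_{j+1})$ is an isomorphism.
\end{lem}

\begin{proof}
The group $v_jT(Q_j)$ is $v_j$-divisible. If $j\geq1$, it vanishes because its weights are bounded below. If $j=0$, it vanishes because it is derived $p$-complete in each weight. By right exactness, $T(Q_{j+1})=T(Q_j)/v_j$.
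\end{proof}

For finite $\F$, the next statement is in \cite[\S8.3]{AKB}.

\begin{prop}\label{prop:top}
There is an isomorphism $T(Q_{n+1})\cong\F_{\Frob}\otimes\F_p[v_{n+1}]$ of $\F_p[v_{n+1}]$-modules, with $\F_{\Frob}$ in weight $p^{n+1}$. In particular, $T(Q_{n+1})$ is concentrated in weights congruent to $1$ modulo $\nu$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:AKHW}(2) to the exact sequence
\[
H^{1,w}\Syn(Q_{n+2})\to T^{w-\nu}(Q_{n+1})\xrightarrow{v_{n+1}}T^w(Q_{n+1})\to T^w(Q_{n+2})\to0.
\]
By induction on $w$, the module $T(Q_{n+1})$ vanishes below weight $p^{n+1}$, is $\F_{\Frob}$ in that weight, and is generated there. If the second term is nonzero, then $w\geq p^{n+1}+\nu\geq p^{n+1}+p^n$, so the first term vanishes. Hence $v_{n+1}$ acts injectively.
\end{proof}

\section{Frobenius and the Nygaard filtration}

Our goal in this section is to prove the two facts about Frobenius that drive the computation.

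\subsection{Frobenius is contracting}
The first fact is a quantitative form of a familiar argument; compare \cite[\S5]{AMMN} and \cite[\S6]{HRW}.

\begin{prop}\label{prop:contract}
Let $M$ be a coefficient comodule with $I_hM=0$, where $h\geq1$. Let $k\geq1$ and $w$ satisfy $k(p^h-2)>w$. Then the following hold in weight $w$.
\begin{enumerate}
\item The restriction of $\varphi$ to $N^k(M)$ factors through $N^{k+1}(M)\to P(M)$.
\item The map $\partial$ vanishes on $H^{*,w}N^k(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
The generator of $J$ has weight $0$. By (N1), the target of \eqref{eq:tower} therefore agrees in weight $w$ with
\[
\Tot\big(N^{-w}P^\bullet(A)\otimes^{\mathbb L}_{\Lambda^\bullet}(J^j\otimes_{L^\bullet}M^\bullet)\big).
\]
Modulo $I_h$, the series $[p](t)/t$ is divisible by $t^{p^h-1}$. So the map $J^j\otimes M^\bullet\to\Lambda^\bullet\otimes M^\bullet$ lands in the submodule $(t^{j(p^h-1)})\otimes M^\bullet$. Thus, in weight $w$, the Frobenius refines to a map of towers
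\[
N^j(M)\longrightarrow N^{j(p^h-1)-w}(M).
\]
For $j\geq k$ we have $j(p^h-1)-w\geq j+1$. This proves (1).

It also gives an endomorphism $\psi$ of the weight $w$ part of $N^k(M)$ that strictly raises the filtration and satisfies $\varphi=\can\circ\psi$. By completeness, $\psi-1$ is an equivalence. Hence $\can$ and $\varphi-\can=\can\circ(\psi-1)$ have the same image on $H^{*,w}N^k(M)$, which proves (2).
\end{proof}

Since $p^{n+2}-2>p^{n+1}$, the proposition applies whenever $h=n+2$, $k\geq1$ and $w\leq p^{n+1}$.

\begin{cor}\label{cor:gens}\leavevmode
\begin{enumerate}
\item Every element of $T^{p^{n+1}}(Q_{n+1})$ has the form $\partial(a\lambda)$ with $a\in\F$.
\item For $a\in\F$ and $0<d\leq p^{n+1}-p^n$, the class $at^d\lambda\in H^1\gr^d(Q_{n+2})$ maps to zero in $H^1(P/N^{d+1})(Q_{n+2})$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), we may replace $Q_{n+1}$ with $Q_{n+2}$ by Proposition~\ref{prop:top}. We work in weight $p^{n+1}$. The map $\partial\colon H^1P\to T$ is onto because $H^2N^0=0$. By \eqref{eq:H1THH} and (N1), the map $H^1N^0\to H^1P$ is onto, and each class in $H^1N^0$ differs from some $a\lambda$ by a class that comes from $H^1N^1$. Proposition~\ref{prop:contract}(2) shows that $\partial$ kills this difference.

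For (2), we may assume by linearity that $a=1$. Let $x\in H^1N^d$ be the lift given by Theorem~\ref{thm:AKHW}(3). Its image in $H^1N^0$ comes from syntomic cohomology, so $\can(x)=\varphi(x)$. By Proposition~\ref{prop:contract}(1), this class comes from $H^1N^{d+1}$.
\end{proof}

\subsection{A cochain from the Frobenius of $\MU$}
The second fact refines the differential from $t^{1-p}$ to $\alpha_1$ in the Tate spectral sequence, which goes back to \cite{BM94}. Let $t_1\in L^1$ be the usual generator of $\mathrm{BP}_*\mathrm{BP}$ of weight $p-1$. We write $\delta$ for the cosimplicial differential, so that $\delta=\eta_R-\eta_L$ on $L^0$.

\begin{prop}\label{prop:c}
There is an element $c\in P^0(\MU)$ of weight $p-1$ such that
\begin{enumerate}
\item $c\equiv ut^{1-p}$ modulo $N^{2-p}$ for some $u\in\Z_p^\times$, and
\item $t_1-\delta c$ is divisible by $[p](t)$ in $P^1(\MU)$.
\end{enumerate}
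Consequently, for $h\geq1$ and $i\geq0$, we have the following in the complex $P(\MU;Q_h)$:
\begin{equation}\label{eq:c}
t_1^{p^i}-\delta(c^{p^i})\in N^{p^i(p^h-p)}(\MU;Q_h).
\end{equation}
\end{prop}

\begin{proof}
Write $B^\bullet=\THH(\MU/\MU^{\otimes\bullet+1})$. Then $B^0=\MU$ and $\pi_*(B^\bullet)^{tC_p}=P^\bullet(\MU)/[p](t)$. Let $y\in\MU^2(\mathbb{CP}^\infty)$ be the $p$-typical orientation. The ring map
\[
\MU\longrightarrow\THH(\MU)\xrightarrow{\varphi_p}\THH(\MU)^{tC_p}
\]
carries $y$ to an orientation $y'$ of $\THH(\MU)^{tC_p}$.

Over $(B^0)^{tC_p}=\MU^{tC_p}$ we can compare $y'$ with the image of $y$ under the canonical map $\MU\to\MU^{tC_p}$. Both orientations are $p$-typical, so
\[
y'\equiv y+\bar c\,y^p\pmod{y^{p+1}}
\]
for some $\bar c\in\pi_{2p-2}\MU^{tC_p}$; see \cite[Lemma~A2.1.26]{Rav86}. Now apply the two coface maps to $(B^1)^{tC_p}$. They agree on $y'$, since it is defined over $\THH(\MU)^{tC_p}$. The two images of $y$ differ by $\pm t_1y^p$ modulo $y^{p+1}$. Comparing coefficients of $y^p$ gives $\delta\bar c=\pm t_1$. We let $c$ be a lift of $\pm\bar c$, with the sign chosen so that (2) holds.

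For weight reasons, $c\equiv ut^{1-p}$ modulo $N^{2-p}$ for some $u\in\Z_p$. The residue of $u$ modulo $p$ can be read off in $\F_p^{tC_p}$. The composite $\MU\to\THH(\MU)^{tC_p}\to\MU^{tC_p}$ is the Tate-valued Frobenius \cite[Corollary~IV.2.4]{NS18}, which is natural for the $\bE_\infty$-map $\MU\to\F_p$. The Tate-valued Frobenius of $\F_p$ is the total Steenrod operation \cite[Theorem~IV.1.15]{NS18}, so it sends $y$ to $y\pm t^{1-p}y^p$. This proves (1).

Write $t_1-\delta c=[p](t)g$. Then $g$ has weight $p$, so $g\in N^{-p}$. Modulo $I_h$ we have $[p](t)\in N^{p^h}$. This proves \eqref{eq:c} for $i=0$. The general case follows by taking $p^i$-th powers, as the cofaces are ring maps and $p\in I_h$.
\end{proof}

\section{Hidden products and Bockstein spectral sequences}

In this section we show that $T(Q_0)\to T(Q_{n+1})$ is an isomorphism and deduce the first three results of the introduction.

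\subsection{Hidden products}

\begin{con}\label{con:E}
Let $0\leq i\leq n$ and put $d_i=p^i(p-1)$. By \cite[\S4.3]{Rav86},
\begin{equation}\label{eq:etaR}
\delta v_{i+1}\equiv v_i\theta_i\pmod{I_i},\qquad\text{where }\ \theta_0=t_1\ \text{ and }\ \theta_i=t_1^{p^i}-v_i^{p-1}t_1\ \text{ for } i\geq1.
\end{equation}
Since $v_i$ is an invariant nonzerodivisor modulo $I_i$, the element $\theta_i$ is a cocycle for $Q_i$. Let $E_i$ be the extension that it classifies. Thus $E_i$ is free over $Q_i$ on classes $e_0$ and $e_1$ of weights $0$ and $d_i$, with $\delta e_0=0$ and $\delta e_1=\theta_ie_0$. By \eqref{eq:etaR}, there is a comodule map
\[
f_i\colon E_i\longrightarrow Q_i,\qquad f_i(e_0)=v_i,\quad f_i(e_1)=v_{i+1},
\]
which raises weights by $p^i-1$.
\end{con}

For $j>i$, the connecting map of the extension $E_i/I_j$ is multiplication by $h_i=[t_1^{p^i}]$. So the next result says that $\partial\lambda$ is divisible by $h_i$.

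\begin{prop}\label{prop:hidden}
For $0\leq i\leq n$, the map $T(Q_{n+1})\to T(E_i/I_{n+1})$ induced by $e_0$ is zero.
\end{prop}

\begin{proof}
Put $w=p^{n+1}$, $d=d_i$ and $E=E_i/I_{n+2}$. The map is $v_{n+1}$-linear, so by Proposition~\ref{prop:top} it suffices to treat weight $w$. By the same proposition, $T(E_i/I_{n+1})$ vanishes below weight $w$, and hence $T^w(E_i/I_{n+1})=T^w(E)$. By Corollary~\ref{cor:gens}(1), it remains to show that $\partial(a\lambda e_0)=0$ in $T^w(E)$ for all $a\in\F$.

Consider the $0$-cochain
\[
z=e_1-c^{p^i}e_0\in N^{-d}(\MU;E)
\]
of weight $d$. Since $e_1\in N^0$ and $d>0$, its image in $\gr^{-d}$ is a unit multiple of $t^{-d}e_0$. By \eqref{eq:c}, the coboundary $\delta z=(t_1^{p^i}-\delta(c^{p^i}))e_0$ lies in $N^{p^{n+2}-p}$, and $p^{n+2}-p\geq w\geq w+1-d$. So $z$ defines a class in $H^{0,d}(N^{-d}/N^{w+1-d})(\MU;E)$. By (N2), multiplication by this class gives the vertical maps in a commutative square
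\[
\begin{array}{ccc}
H^{1,w-d}\gr^d(Q_{n+2})&\longrightarrow&H^{1,w-d}(N^{d-w}/N^{d+1})(Q_{n+2})\\[3pt]
\big\downarrow&&\big\downarrow\\[3pt]
H^{1,w}\gr^0(E)&\longrightarrow&H^{1,w}(N^{-w}/N^{1})(E).
\end{array}
\]
By (N1), we may replace $N^{d-w}$ and $N^{-w}$ with $P$ in the right column.

The top map kills $at^d\lambda$ by Corollary~\ref{cor:gens}(2). The left map sends $at^d\lambda$ to a unit multiple of $a\lambda e_0$. Therefore the class $a\lambda e_0\in H^{1,w}P(E)$ vanishes in $H^{1,w}(P/N^1)(E)$, so it comes from $H^{1,w}N^1(E)$. Now Proposition~\ref{prop:contract}(2) gives $\partial(a\lambda e_0)=0$.
\end{proof}

\subsection{The $v_n$-Bockstein}

\begin{prop}\label{prop:vn}
The map $T(Q_n)\to T(Q_{n+1})$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\tilde\beta$ be the connecting map of $Q_n\xrightarrow{v_n}Q_n\to Q_{n+1}$, and let $\beta$ be its reduction modulo $v_n$. The image of $\tilde\beta$ in $T(Q_n)$ is the kernel of $v_n$. If $\beta\colon H^1\Syn(Q_{n+1})\to T(Q_{n+1})$ is onto, it follows that $v_nT(Q_n)=v_n^2T(Q_n)$, and Lemma~\ref{lem:nak} applies. By Proposition~\ref{prop:top} and Corollary~\ref{cor:gens}(1), it therefore suffices to show that $v_{n+1}^k\partial(a\lambda)$ is in the image of $\beta$ for all $k\geq0$ and $a\in\F$.

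We start with $k=0$, which is the differential found in \cite[\S8.3]{AKB}. By Theorem~\ref{thm:AKB}(1) and the connectivity of $\Krel(A)$, the complex $\Syn(Q_0)$ is acyclic in weights $1,\dots,m$. Since $\sum_{j=1}^{n-1}(p^j-1)<m$, the iterated cofiber $\Syn(Q_n)$ is acyclic in weight $m$. Thus $v_n\cdot1=0$ in $H^0\Syn(Q_n)$, and hence in $H^0N^0(Q_n)$. Both $v_n$ and $\lambda$ come from the graded commutative ring $H^*N^0(\MU;Q_n)$, so $v_n\cdot a\lambda=0$ in $H^1N^0(Q_n)$. We may therefore choose
\[
b\in H^{0,\,p^{n+1}+m}N^0(Q_{n+1})\qquad\text{with}\qquad\beta(b)=a\lambda.
\]
The class $x=\partial b\in H^1\Syn(Q_{n+1})$ satisfies $\beta(x)=\pm\partial(a\lambda)$.

Next, we claim that $h_nx=0$. By \eqref{eq:c}, the image of $h_n$ in $H^1P(\MU;Q_{n+1})$ comes from Nygaard filtration $p^n(p^{n+1}-p)$, which is at least $p^{n+1}$ because $n\geq1$. By (N2), the class $h_nb\in H^1P(Q_{n+1})$ comes from $H^1N^{p^{n+1}}(Q_{n+1})$. Its weight is $p^{n+1}+m+d_n=2p^{n+1}-1$. Since $p^{n+1}\geq4$, we have
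\[
p^{n+1}(p^{n+1}-2)>2p^{n+1}-1.
\]
So Proposition~\ref{prop:contract}(2), with $h=n+1$, gives $h_nx=\pm\partial(h_nb)=0$.

Finally, $\beta$ is the connecting map of the extension $Q_n/v_n^2$ of $Q_{n+1}$ by itself. By \eqref{eq:etaR}, multiplication by $v_{n+1}$ on $Q_n/v_n^2$ fails to be a comodule map by the term $v_nt_1^{p^n}$. This gives the identity $\beta v_{n+1}-v_{n+1}\beta=\pm h_n$ in $\mathrm{Ext}^1(Q_{n+1},Q_{n+1})$. As $h_n$ commutes with $v_{n+1}$, we obtain
\[
\beta(v_{n+1}^kx)=v_{n+1}^k\beta(x)\pm kv_{n+1}^{k-1}h_nx=\pm v_{n+1}^k\partial(a\lambda).\qedhere
\]
\end{proof}

\subsection{The remaining Bocksteins}

\begin{thm}\label{thm:top}
For $0\leq i\leq n$, the map $T(Q_i)\to T(Q_{i+1})$ is an isomorphism.
\end{thm}

\begin{proof}
We use descending induction on $i$. The case $i=n$ is Proposition~\ref{prop:vn}. Let $i<n$, and assume that $T(Q_j)\to T(Q_{n+1})$ is an isomorphism for $i<j\leq n+1$. In what follows, congruences are modulo $\nu$. By Proposition~\ref{prop:top} and the exact sequence
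\begin{equation}\label{eq:Eseq}
T^w(Q_j)\xrightarrow{e_0}T^w(E_i/I_j)\longrightarrow T^{w-d_i}(Q_j),
\end{equation}
the group $T^w(E_i/I_j)$ vanishes for these $j$ unless $w\equiv1$ or $w\equiv1+d_i$. We claim that
\begin{equation}\label{eq:claim}
T^w(E_i/I_j)=0\qquad\text{for $w\equiv1$ and $i<j\leq n+1$.}
\end{equation}
For $j=n+1$, the first map of \eqref{eq:Eseq} is zero by Proposition~\ref{prop:hidden}, and the last group is zero because $0<d_i<\nu$. For $i<j\leq n$, we use the exact sequence
\[
T^{w-(p^j-1)}(E_i/I_j)\xrightarrow{v_j}T^w(E_i/I_j)\longrightarrow T^w(E_i/I_{j+1}).
\]
Since $d_i<p^n$, we have
\[
0<p^j-1<p^j-1+d_i<2p^n-1\leq\nu.
\]
So $w-(p^j-1)$ is congruent to neither $1$ nor $1+d_i$, and the first group vanishes. The claim follows by descending induction on $j$.

Now let $x\in T^w(Q_i)$. By Lemma~\ref{lem:nak}, it suffices to show that $v_ix\in v_i^2T(Q_i)$. If $w\not\equiv1$, then $T^w(Q_{i+1})=0$, so $x$ is already divisible by $v_i$.

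If $w\equiv1$, then \eqref{eq:claim} for $j=i+1$ shows that $xe_0=v_ix'$ for some $x'\in T(E_i)$. Applying $f_i$ gives
\[
v_ix=v_if_i(x').
\]
The composite of $f_i$ with $Q_i\to Q_{i+2}$ is zero, so $f_i(x')$ vanishes in $T(Q_{i+2})$. Since $i+1\leq n$, the map $T(Q_{i+1})\to T(Q_{i+2})$ is an isomorphism by induction. Hence $f_i(x')$ vanishes in $T(Q_{i+1})$, which means that it is divisible by $v_i$.
\end{proof}

\subsection{Cardinality of algebraic K-theory}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Theorems~\ref{thm:AKB}(1) and~\ref{thm:top},
\[
\pi_{2r}\Krel(A)\cong T^{r+1}(Q_0)\cong T^{r+1}(Q_{n+1}).
\]
By Proposition~\ref{prop:top}, this group is $\F_{\Frob}$ if $r+1=p^{n+1}+k\nu$ for some $k\geq0$, and zero otherwise. The condition says that $r=(k+1)\nu$.

For the last statement, let $w=r+1$ for such an $r$. By \eqref{eq:claim} we have $T^w(E_0)/p=0$, so $T^w(E_0)=0$ by derived $p$-completeness. Therefore the connecting map
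\[
[t_1]\colon H^{1,w-(p-1)}\Syn(Q_0)\longrightarrow T^w(Q_0)
\]
is onto. The motivic spectral sequence is a module over the Adams--Novikov spectral sequence, in which $[t_1]$ detects $\alpha_1$. By Theorem~\ref{thm:AKB}(1), the map above is, up to a unit, multiplication by $\alpha_1$ from $\pi_{2r-2p+3}\Krel(A)$ to $\pi_{2r}\Krel(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We have $\K_0(A)=\K_0(\F_q)=\Z$. By \cite{Qui72}, $\K_{2r}(\F_q)=0$ for $r\geq 1$, and $\K_{2r+1}(\F_q)=\Z/(q^{r+1}-1)$ for $r\geq0$. These orders are prime to $p$, while the relative groups are $p$-groups. So
\[
\K_s(A)\cong\pi_s\Krel(A)\oplus\K_s(\F_q)\qquad(s\geq1).
\]
The trace identifies $(\F_q)_{\Frob}$ with $\Z/p$. The result follows from Theorems~\ref{thmA} and~\ref{thm:AKB}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
It is shown in \cite[\S8.4]{AKB} that the localization sequence breaks into short exact sequences
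\[
0\to\K_s(k(n)_{\F_q})\to\K_s(K(n)_{\F_q})\to\K_{s-1}(\F_q)\to0.
\]
For $s=2r+1\geq3$, the last group is zero. For $s=2r\geq 2$, the outer groups are cyclic, of coprime orders $p^{\epsilon(r)}$ and $q^r-1$.
\end{proof}

\section{On the odd K-groups in low degrees}

The goal of this section is to prove Theorem~\ref{thmD}. We embed the relative K-groups in $\pi_*\TC^+(A)$ and show that the latter groups are cyclic over $W(\F)$ in the relevant range.

\begin{lem}\label{lem:plus}
Let $w\leq p^{n+1}$. Then $H^{s,w}(P/N^0)(Q_0)=0$ for $s\neq0$, and $H^{0,w}(P/N^0)(Q_{n+1})$ has dimension at most one over $\F$.
\end{lem}

\begin{proof}
In weight $w$, the complex $P/N^0$ has a finite filtration with quotients $\gr^j$ for $-w\leq j\leq-1$. Since $w+j<p^{n+1}$, these have no cohomology in positive degrees by \eqref{eq:H1THH}. This proves the first statement.

By Theorem~\ref{thm:AKHW}(1), the group $H^{0,w}\gr^j(Q_{n+1})$ is spanned by $t^j\mu^{w+j}$ if $w+j\leq m$, and is zero otherwise. So it suffices to show that the connecting map
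\[
H^{-1,w}\gr^{j-1}(Q_{n+1})\longrightarrow H^{0,w}\gr^j(Q_{n+1})
\]
is onto for $1\leq w+j\leq m$. This holds with $\F$ in place of $A$: the relation $t\mu=p$ in $\pi_*\TC^-(\F)$ makes $t^j\mu^{w+j}$ divisible by $p$ in $H^0(N^{j-1}/N^{j+1})(\F;Q_0)$. The map $A\to\F$ induces an isomorphism on the source, since it induces an equivalence on $\gr^0$ in weights less than $m$. It induces an injection on the target by Theorem~\ref{thm:AKHW}(1). The result for $A$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Note that $p^{n+1}-p=pm$. Let $Y$ be the quotient of $\THH(A)$ by the $2pm$-th stage of the May filtration associated with the Whitehead tower of $A$, as in \cite[\S4.2]{AKB}. That stage is $2pm$-connective. The fiber $Y_{\mathrm{rel}}$ of $Y\to\THH(\F)$ has a finite filtration with quotients
\[
\THH(\F)\otimes\big(S^1_+\wedge_{C_a}S^{2ma}\big),\qquad1\leq a<p.
\]
As $a$ is prime to $p$, each quotient has vanishing Tate constructions and has $S^1$-homotopy orbits $\Sigma^{2ma}\THH(\F)$. Hence $Y^{tS^1}\simeq\TP(\F)$, the spectrum $Y_{hS^1}$ is even, and $\TC(Y_{\mathrm{rel}})\simeq\Sigma(Y_{\mathrm{rel}})_{hS^1}$.

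By \cite[\S4.2]{AKB}, the map $\Krel(A)\to\TC(Y_{\mathrm{rel}})$ is an isomorphism on $\pi_s$ for $s\leq2pm$. Thus, for $r<pm$, the group $\pi_{2r+1}\Krel(A)$ is isomorphic to a $W(\F)$-submodule of $\pi_{2r}Y_{hS^1}$ of length $\lfloor r/m\rfloor$. It remains to show that $\pi_{2r}Y_{hS^1}$ is a cyclic $W(\F)$-module.

The norm sequence for $Y$ gives maps of connective even $\bS_{W(\F)}$-modules
\[
Z_1=\tau_{\geq0}\Sigma^{-2}\TP(\F)\longrightarrow Z_2=Y_{hS^1}\longrightarrow Z_3=\TC^+(\F),
\]
whose composite is onto in homotopy. Since $\pi_{2r}Z_1=W(\F)$, it suffices to show that the first map is onto on $\pi_{2r}$ for $r<pm$.

For a connective even $p$-local spectrum $Z$, consider
\[
C(Z;M)=\Tot\big(\pi_*(Z\otimes\MU^{\otimes\bullet+1})\otimes^{\mathbb L}_{L^\bullet}M^\bullet\big),\qquad\Phi_j(Z)=H^0C(Z;Q_j).
\]
The spectra $Z\otimes(\MU/\bS_{(p)})^{\otimes s}$ are all even, so the Adams--Novikov resolution of $Z$ is exact on homotopy groups. Therefore $C(Z;Q_0)$ has cohomology $\pi_*Z$, concentrated in $H^0$, and
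\[
\Phi_0(Z)=\pi_*Z,\qquad\Phi_{j+1}(Z)=\Phi_j(Z)/v_j.
\]
In particular, $\Phi_{n+1}(Z_1)\to\Phi_{n+1}(Z_3)$ is onto. The spectrum $Z_3$ is a $\Z$-module, so $\Phi_{n+1}(Z_3)=(\pi_*Z_3)/p$, which is nonzero in each weight $r\geq0$.

Next consider the natural map
\[
\TC^+(A)\otimes\MU^{\otimes\bullet+1}\longrightarrow\TC^+(A/\MU^{\otimes\bullet+1}).
\]
For $r<pm$, it induces a map from the weight $r$ part of $C(Z_2;M)$ to the weight $r+1$ part of $(P/N^0)(M)$. For $M=Q_0$ this is an equivalence. Indeed, both sides compute $\pi_{2r}\TC^+(A)$, the target because its motivic spectral sequence collapses in this range by Lemma~\ref{lem:plus}. By taking cofibers, it is an equivalence for every $Q_j$. So Lemma~\ref{lem:plus} shows that $\Phi_{n+1}(Z_2)$ has dimension at most one in each weight $r<pm$.

It follows that $\Phi_{n+1}(Z_1)\to\Phi_{n+1}(Z_2)$ is onto in these weights. Let $D_j$ be the cokernel of $\Phi_j(Z_1)\to\Phi_j(Z_2)$. Then $D_{j+1}=D_j/v_j$, and $D_j$ is concentrated in nonnegative weights and has finite length in each. By descending induction on $j$, the group $D_0$ vanishes in weights less than $pm$, as required.
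\end{proof}

\begin{thebibliography}{AMMN}

\bibitem[AKB]{AKB} G.~Angelini-Knoll and H.~\"O.~Bay{\i}nd{\i}r, \emph{On the integral algebraic K-theory of Morava K-theory}, arXiv:2607.21567.

\bibitem[AKHW]{AKHW} G.~Angelini-Knoll, J.~Hahn and D.~Wilson, \emph{Syntomic cohomology of Morava K-theory}, arXiv:2410.07048.

\bibitem[AMMN]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. \textbf{171} (2022), 3707--3806.

\bibitem[AR12]{AR12} C.~Ausoni and J.~Rognes, \emph{Algebraic K-theory of the first Morava K-theory}, J. Eur. Math. Soc. \textbf{14} (2012), 1041--1079.

\bibitem[BMS19]{BMS19} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019), 199--310.

\bibitem[BM94]{BM94} M.~B\"okstedt and I.~Madsen, \emph{Topological cyclic homology of the integers}, Ast\'erisque \textbf{226} (1994), 57--143.

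\bibitem[DGM13]{DGM13} B.~I.~Dundas, T.~G.~Goodwillie and R.~McCarthy, \emph{The local structure of algebraic K-theory}, Algebra and Applications 18, Springer, 2013.

\bibitem[HRW]{HRW} J.~Hahn, A.~Raksit and D.~Wilson, \emph{A motivic filtration on the topological cyclic homology of commutative ring spectra}, arXiv:2206.11208.

\bibitem[NS18]{NS18} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018), 203--409.

\bibitem[Qui72]{Qui72} D.~Quillen, \emph{On the cohomology and K-theory of the general linear groups over a finite field}, Ann. of Math. \textbf{96} (1972), 552--586.

\bibitem[Rav86]{Rav86} D.~C.~Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[Rog14]{Rog14} J.~Rognes, \emph{Algebraic K-theory of strict ring spectra}, Proceedings of the International Congress of Mathematicians, Seoul 2014, Vol.~II, 1259--1283.

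\end{thebibliography}

\end{document}
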